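\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\Ent}{Ent}

\title{Off-diagonal Ramsey numbers via entropy minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For fixed $s$, Ajtai, Koml\'os, and Szemer\'edi improved the Erd\H{o}s--Szekeres bound on the Ramsey number $r(s,t)$ by a factor of order $\log^{s-2}t$. We prove that this saving persists when $s$ grows polynomially with $t$, namely that
\[
r(s,t)\le\Big(\frac{C_\varepsilon}{\log t}\Big)^{s-2}\binom{s+t-2}{s-1}
\]
for $3\le s\le t^{1/2-\varepsilon}$. For all $3\le s\le t/3$ we prove the same bound with $C/\log\log(t/s)$ in place of $C_\varepsilon/\log t$. The Erd\H{o}s--Szekeres bound is therefore too large by a factor superexponential in $s$ whenever $s=o(t)$. For $s\gg\log t$, the method of Campos, Griffiths, Morris, and Sahasrabudhe gave an exponential saving.
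\end{abstract}

\section{Introduction}

The Ramsey number $r(s,t)$ is the least $N$ for which every $N$-vertex graph contains a clique of order $s$ or an independent set of order $t$. Upper bounds for it are measured against the inequality
\begin{equation}\label{eq:ES}
r(s,t)\le\binom{s+t-2}{s-1}
\end{equation}
of Erd\H{o}s and Szekeres \cite{ES}. When $s$ is fixed, one can save a logarithm for each unit of $s-2$.

\begin{theorem}\label{thm:AKS}
(Ajtai, Koml\'os, and Szemer\'edi \cite{AKS}.) For every $s\ge3$ there is a constant $C_s$ such that $r(s,t)\le C_st^{s-1}/\log^{s-2}t$ for all $t\ge2$.
\end{theorem}

Li, Rousseau, and Zang \cite{LRZ}, extending work of Shearer \cite{Sh}, showed that $C_s$ can be replaced by $1+o(1)$ as $t\to\infty$. Theorem~\ref{thm:AKS} is now known to be nearly sharp. Mubayi and Verstra\"ete \cite{MuVe} matched it up to a factor of $\log^{s-2}t$ assuming that optimal pseudorandom $K_s$-free graphs exist, and He and Wigderson \cite{HW} extended both bounds to several colors. The same lower bound was proved unconditionally by Mattheus and Verstra\"ete \cite{MaVe} for $s=4$ and by Brada\v{c} \cite{Br} for all $s$. Recent preprints \cite{Chen,OA5,OA6} show that the power of the logarithm in Theorem~\ref{thm:AKS} is also correct.

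Much less is known when $s$ grows with $t$. Brada\v{c} \cite{Br} proved that $r(s,t)\ge(t/s)^{(1-o(1))s}$ when $s$ and $t/s$ both tend to infinity, while \eqref{eq:ES} gives $r(s,t)^{1/s}=O(t/s)$. The proof of Theorem~\ref{thm:AKS} improves on \eqref{eq:ES} for $s\ll\log t$. Beyond this range, the main tool is the book method of Campos, Griffiths, Morris, and Sahasrabudhe \cite{CGMS}, as developed by Gupta, Ndiaye, Norin, and Wei \cite{GNNW}. Together with an argument of R\"odl for $s=\Theta(\log t)$, these give the following uniform statement.

\begin{theorem}\label{thm:exp}
(See Morris \cite{Mo}.) There is a $\delta>0$ such that for all large $t$ and all $3\le s\le t$,
\[
r(s,t)\le e^{-\delta s}\binom{s+t-2}{s-1}.
\]
\end{theorem}

Theorem~\ref{thm:exp} leaves open whether $r(s,t)^{1/s}$ has order $t/s$ once $s\gg\log t$. We show that it does not, for any $s=o(t)$, and that the full saving of Theorem~\ref{thm:AKS} survives until $s$ is almost $\sqrt t$.

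\begin{theorem}\label{thm:main}
{\rm(a)} For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that if $3\le s\le t^{1/2-\varepsilon}$, then
\[
r(s,t)\le\Big(\frac{C_\varepsilon}{\log t}\Big)^{s-2}\binom{s+t-2}{s-1}.
\]
{\rm(b)} There is an absolute constant $C$ such that if $3\le s\le t/3$, then
\[
r(s,t)\le\Big(\frac{C}{\log\log(t/s)}\Big)^{s-2}\binom{s+t-2}{s-1}.
\]
\end{theorem}

For fixed large $s$, part (a) lowers the leading constant in Theorem~\ref{thm:AKS} from $1+o(1)$ to $2^{O(s)}/s!$. For growing $s$, it can be compared with Brada\v{c}'s construction.

\begin{corollary}\label{cor}
If $\log t\le s\le t^{1/2-\varepsilon}$ and $t\to\infty$, then
\[
\Omega\Big(\frac{t}{s\log^2t}\Big)\le r(s,t)^{1/s}\le O\Big(\frac{t}{s\log t}\Big),
\]
with constants depending only on $\varepsilon$.
\end{corollary}

We expect that $\log\log(t/s)$ in part (b) can be replaced by $\log(t/s)$, but our argument does not give this. It also does not treat more than two colors, or determine the order of $r(s,t)$ for fixed $s$.

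Theorem~\ref{thm:main} follows from a statement about independent sets. The next definition records the only properties of a minimal counterexample that we use.

\begin{definition}
A graph on $N$ vertices is {\it $(s,p)$-sparse} if $N\ge p^{-s/2}$ and, for each $1\le i\le s/10$, every clique of order $i$ has at most $p^iN$ common neighbors.
\end{definition}

To recover \eqref{eq:ES} up to a factor $2^{O(s)}$, one would need independent sets of order $s/p$ in such graphs. We gain a factor that tends to infinity as $p\to0$, however large $s$ is.

\begin{proposition}\label{prop}
Let $0<\varepsilon\le1/2$, let $p>0$ be sufficiently small in terms of $\varepsilon$, and let $G$ be $(s,p)$-sparse.

{\rm(a)} If $200/\varepsilon\le s\le p^{\varepsilon-1}$, then $\alpha(G)\ge10^{-5}\varepsilon\,(s/p)\log(1/p)$.

{\rm(b)} If $s\ge p^{-1/2}$, then $\alpha(G)\ge10^{-5}(s/p)\log\log(1/p)$.
\end{proposition}

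Throughout, logarithms are natural and $m=\log(1/p)$. We put $A(u,v)=1$ if $u$ and $v$ are equal or adjacent in $G$, and $A(u,v)=0$ otherwise. For a kernel $W$ and functions $\xi,\zeta$ we write $W(\xi,\zeta)=\sum_{u,v}W(u,v)\xi(u)\zeta(v)$. Sparseness enters mainly through the following lemma, which controls the edge density even between sets of relative size $e^{-s}$.

\begin{lemma}\label{lem:drc}
Let $p$ be sufficiently small, let $s\ge10$, and let $G$ be an $(s,p)$-sparse graph on $N$ vertices with $\alpha(G)\le sm/p$. If $c\ge0$ and $\xi,\zeta:V(G)\to[0,e^c/N]$ each have sum at most $1$, then
\[
A(\xi,\zeta)\le pm\,e^{40c/s}.
\]
\end{lemma}

We prove Proposition~\ref{prop} and Theorem~\ref{thm:main} in the next section. The appendices contain the proof of Lemma~\ref{lem:drc}, which uses dependent random choice, and the lower bound in Corollary~\ref{cor}, which follows \cite{Br}.

\section{The Proof}

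As in Shearer's argument \cite{Sh}, we build an independent set one vertex at a time. The danger is that the remaining vertices become denser as we go. To prevent this we weight them, and after every step we choose new weights minimizing the sum of the edge density and an entropy penalty. Optimizing such a functional is an idea taken from the recent proof of the Ajtai--Erd\H{o}s--Koml\'os--Szemer\'edi conjecture \cite{OAI}, where the clique size is fixed.

Let $\Omega$ be a finite set and let $W:\Omega^2\to[0,1]$ be symmetric. Put $g(z)=(1+z)\log(1+z)-z$, which is nonnegative for $z\ge0$. For a probability measure $\mu$ on $\Omega$ and $h\ge1$, define
\[
\Ent(\mu)=\frac1{|\Omega|}\sum_{v}g\big(|\Omega|\mu(v)\big),\qquad
\Phi_h(\mu)=\frac{W(\mu,\mu)}{2p}+\frac{\Ent(\mu)}{h}.
\]
We write $D(\nu\|\mu)=\sum_v\nu(v)\log(\nu(v)/\mu(v))$ for relative entropy.

\begin{lemma}\label{lem:min}
Suppose that $\mu$ minimizes $\Phi_h$ among the probability measures on some $U\subseteq\Omega$, and that $\Phi_h(\mu)\le4$. Let $S$ be the support of $\mu$, and put
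\[
d(v)=\sum_uW(v,u)\mu(u),\qquad \iota(v)=\log\big(1+|\Omega|\mu(v)\big).
\]
Then $\E_\mu\iota\le\Ent(\mu)+1$, and every $v\in S$ has $d(v)\le9p$ and $\iota(v)\le9h$. Moreover, every probability measure $\nu$ on $S$ satisfies
\begin{equation}\label{eq:var}
0\le h\big(\Phi_h(\nu)-\Phi_h(\mu)\big)\le\frac{h}{2p}W(\nu-\mu,\nu-\mu)+D(\nu\|\mu).
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from $z\log(1+z)\le g(z)+z$. The derivative of $\Phi_h$ with respect to $\mu(v)$ is $d(v)/p+\iota(v)/h$, and by minimality it takes a constant value $\gamma$ on $S$. Averaging with respect to $\mu$ gives $\gamma\le2\Phi_h(\mu)+1\le9$. Since $d$ and $\iota$ are nonnegative, the bounds on them follow.

As $g''(z)\le1/z$, for $z>0$ and $y\ge0$ we have
\[
g(y)-g(z)-g'(z)(y-z)\le y\log(y/z)-y+z.
\]
Now expand $\Phi_h(\nu)$ around $\mu$. The linear term is $\gamma\sum_{v\in S}(\nu(v)-\mu(v))=0$, and what remains is bounded as in \eqref{eq:var}.
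\end{proof}

In proving Proposition~\ref{prop} we may assume that $\alpha(G)\le sm/p$, so that Lemma~\ref{lem:drc} applies. We write $V=V(G)$ and $N=|V|$, and use without comment that $p$ is small. Part (a) is short, because in its range Lemma~\ref{lem:drc} shows that the edges inside a neighborhood are negligible.

\begin{proof}[Proof of Proposition~\ref{prop}(a).]
Take $\Omega=V$, $W=A$, and $h=\varepsilon sm/1000$. Let $U$ be the set of vertices that are neither equal nor adjacent to a vertex already chosen, and let $\mu$ minimize $\Phi_h$ on $U$. Initially $U=V$, and the uniform measure shows that $\Phi_h(\mu)\le2$. We claim that while $\Phi_h(\mu)\le4$, we can choose one more vertex and increase the minimum by at most $11p/h$. This gives $\alpha(G)\ge h/(11p)$, which suffices.

Choose any $x\in S$, and let $\mu_x(y)=A(x,y)\mu(y)$. This measure has mass $d=d(x)\le9p$, and its values are at most $e^{9h}/N$. Applying Lemma~\ref{lem:drc} to $\mu_x/(9p)$ with $c=9h+m$ gives
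\[
A(\mu_x,\mu_x)\le81m\,p^{3-0.6\varepsilon}.
\]
The probability measure $\nu=(\mu-\mu_x)/(1-d)$ is supported on the new set $U$, and $D(\nu\|\mu)=-\log(1-d)\le10p$. Since $\nu-\mu=(d\mu-\mu_x)/(1-d)$ and $A(\mu,\mu)\le8p$,
\[
A(\nu-\mu,\nu-\mu)\le2\big(d^2A(\mu,\mu)+A(\mu_x,\mu_x)\big)\le200m\,p^{3-0.6\varepsilon}.
\]
As $h\le mp^{\varepsilon-1}$, the right side of \eqref{eq:var} is at most $100m^2p^{1+0.4\varepsilon}+10p\le11p$, as claimed.
\end{proof}

For $s\gg1/p$ this argument breaks down. The loss in one step now depends on the density of a neighborhood to within a relative error of about $1/(ph)$, far beyond the precision of Lemma~\ref{lem:drc}. We get around this in two stages. First, we work with many copies of $V$ and ignore the edges inside each copy. One copy can then be reweighted with no quadratic cost, and minimality forces an exponential moment bound on codegrees. Second, we amplify small deviations of codegrees by a random reweighting, until Lemma~\ref{lem:drc} can detect them. The amplification resembles the sifting argument of Kelley and Meka \cite{KM}. The moment bound ensures that it is not dominated by rare pairs of large codegree.

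Assume from now on that $s\ge p^{-1/2}$. Let $L=\lceil p^{-0.1}\rceil$ and $\Omega=V\times[L]$, and call the sets $\Omega_i=V\times\{i\}$ {\it parts}. Extend $A$ to $\Omega$ by ignoring second coordinates. By projecting to $V$, we see that Lemma~\ref{lem:drc} holds for functions on $\Omega$, with $|\Omega|$ in place of $N$. Define
\[
W(x,y)=\begin{cases}pL&\text{if $x$ and $y$ lie in the same part,}\\ A(x,y)&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:step}
Let $sm^{1/3}\le h\le sm^{2/3}$ and $h'=h/(1-5000p/s)$. Suppose that $\mu$ minimizes $\Phi_h$ on $U\subseteq\Omega$ and that $\Phi_h(\mu)\le4$. Then there are $x\in U$ and a probability measure $\nu$ on $\{y\in U:A(x,y)=0\}$ with
\[
\Phi_{h'}(\nu)\le\Phi_h(\mu)+\frac{150p\log m}{h}.
\]
\end{lemma}

\begin{proof}
We use the notation of Lemma~\ref{lem:min}, and all points below lie in $S$. Let $w_i=\mu(\Omega_i)$, discard the parts with $w_i=0$, and let $\mu_i$ be $\mu$ conditioned on $\Omega_i$. Any $v\in\Omega_i$ has $pLw_i\le d(v)\le9p$, so $w_i\le9/L$.

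\medskip\noindent{\it Step 1: good vertices.}
Let $b_i(x)=\sum_yA(x,y)\mu_i(y)$. Call $x$ {\it good} if $b_i(x)\le p^{0.8}$ for every $i$, and $b_i(x)\le p^{0.98}$ when $x\in\Omega_i$. We claim that the set $X$ of good points has $\mu(X)\ge1/2$.

For each $i$ we have $\sum_{x\notin\Omega_i}\mu(x)b_i(x)\le\E_{\mu_i}d\le9p$. By Markov's inequality, the points that fail because of a part other than their own have mass at most $9Lp^{0.2}$. The parts with $w_i<p$ have total mass at most $Lp$. If $w_i\ge p$, then $\mu_i\le e^{10h}/|\Omega|$ pointwise, so Lemma~\ref{lem:drc} gives
\[
\E_{\mu_i}b_i=A(\mu_i,\mu_i)\le pm\,e^{400m^{2/3}}\le p^{0.99}.
\]
Hence $\mu(X)\ge1-9Lp^{0.2}-Lp-p^{0.01}\ge1/2$.

For $x\in X$, the part containing $x$ contributes at most $9p^{1.08}$ to the sum $b(x)=\sum_iw_ib_i(x)$, and the other parts contribute at most $d(x)$. Thus $b(x)\le10p$.

\medskip\noindent{\it Step 2: the cost of choosing $x$.}
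Fix $x\in X$ and write $b_i=b_i(x)$. Let $\nu_{x,i}$ be $\mu_i$ conditioned on $A(x,\cdot)=0$, and let $\nu_x=\sum_iw_i\nu_{x,i}$. Then $\nu_x=(1-u_x)\mu$, where
\[
u_x(y)=\frac{A(x,y)-b_i}{1-b_i}\in[-2p^{0.8},1]\qquad(y\in\Omega_i).
\]
Note that $\E_\mu u_x=0$, that $\E_\mu|u_x|=2b(x)\le20p$, and that
\[
D(\nu_x\|\mu)=-\sum_iw_i\log(1-b_i)\le20p.
\]
For $y\in\Omega_i$, define
\[
\phi_x(y)=\sum_zW(y,z)u_x(z)\mu(z),\qquad a_i(x)=\E_{\nu_{x,i}}\phi_x,\qquad
\psi_x(y)=\frac hp\big(\phi_x(y)-a_i(x)\big).
\]
Thus $\psi_x(y)$ is a centered and rescaled codegree of $x$ and $y$. Since $\E_{\nu_{x,i}}\psi_x=0$,
\[
Q(x):=\frac hpW(\nu_x-\mu,\nu_x-\mu)=\sum_iw_i\E_{\mu_i}\psi_x=\sum_iQ_i(x),
\]
where $Q_i(x)=\sum_{y\in\Omega_i}\mu(y)A(x,y)\psi_x(y)$. With $\Lambda(x)=Q(x)/2+20p$, inequality \eqref{eq:var} gives
\begin{equation}\label{eq:cost}
0\le h\big(\Phi_h(\nu_x)-\Phi_h(\mu)\big)\le\Lambda(x).
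\end{equation}

\medskip\noindent{\it Step 3: an exponential moment.}
Let $\xi$ be any probability measure on $S\cap\Omega_i$, and put $\tau=w_i(\xi-\nu_{x,i})$. Since $\tau$ has sum zero and $W$ is constant on $\Omega_i^2$, we have $W(\tau,\tau)=0$. We also have
\[
\frac hpW(\nu_x-\mu,\tau)=-w_i\E_\xi\psi_x,\qquad D(\nu_x+\tau\|\mu)\le20p+w_iD(\xi\|\mu_i).
\]
Applying \eqref{eq:var} to the probability measure $\nu_x+\tau$ therefore yields
\begin{equation}\label{eq:stable}
\E_\xi\psi_x\le D(\xi\|\mu_i)+\Lambda(x)/w_i.
\end{equation}

First take $\xi$ to be $\mu_i$ conditioned on $A(x,\cdot)=1$. We obtain
\begin{equation}\label{eq:crude}
Q_i(x)\le w_ib_i\log(1/b_i)+b_i\Lambda(x),
\end{equation}
where both sides are zero if $b_i=0$. By concavity $\sum_iw_ib_i\log(1/b_i)\le10pm$, and $\sum_ib_i\le2p^{0.7}$. Summing \eqref{eq:crude} gives $\Lambda(x)\le5pm+p^{0.7}\Lambda(x)+20p$, so $\Lambda(x)\le6pm$.

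Call $\Omega_i$ {\it large} if $w_i\ge\sqrt p$, and {\it small} otherwise. By \eqref{eq:crude},
\begin{equation}\label{eq:small}
\sum_{\Omega_i\text{ small}}Q_i(x)\le Lp^{1.3}m+12p^{1.7}m\le p.
\end{equation}
For a large part, take $\xi$ proportional to $e^{\psi_x}\mu_i$ in \eqref{eq:stable}. This gives
\begin{equation}\label{eq:moment}
\E_{\mu_i}e^{\psi_x}\le e^{\Lambda(x)/w_i}\le e^{6m\sqrt p}\le2.
\end{equation}

\medskip\noindent{\it Step 4: amplification.}
Fix a large part $\Omega_i$. Let $j=\lfloor s/m\rfloor$ and $\eta=\sqrt{2jp/h}$, so that $\eta\ge\sqrt p/m$. For $x\in X$ we have $\nu_{x,i}\le2\mu/\sqrt p$, and so
\[
|a_i(x)|\le\frac2{\sqrt p}\E_\mu|\phi_x|\le\frac2{\sqrt p}\cdot9p\cdot20p\le\frac{\eta^2}2.
\]
Sample $z_1,\ldots,z_j$ independently from $\mu$. For $x\in X$ and $y\in\Omega_i$, put
\[
F(x)=\Big(1+\frac{a_i(x)}{\eta^2}\Big)^{-j}\prod_{r=1}^j\Big(1+\frac{u_x(z_r)}\eta\Big),\qquad
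H(y)=\prod_{r=1}^j\Big(1+\frac{W(y,z_r)-d(y)}\eta\Big).
\]
Every factor in the two products lies in $[1/2,1/(2p)]$. Hence $F$ and $H$ are positive, with
\[
\frac{\max F}{\min F}\le(3/p)^j\le e^{2s},\qquad\frac{\max H}{\min H}\le p^{-j}\le e^s.
\]
Under $\mu$, the functions $u_x$ and $W(y,\cdot)-d(y)$ have mean zero and covariance $\phi_x(y)$. Therefore
\begin{equation}\label{eq:kernel}
\kappa(x,y):=\E[F(x)H(y)]=\Big(\frac{\eta^2+\phi_x(y)}{\eta^2+a_i(x)}\Big)^j=\Big(1+\frac{\vartheta\psi_x(y)}j\Big)^j,
\end{equation}
where $\vartheta=\eta^2/(2\eta^2+2a_i(x))\in[1/3,1]$ does not depend on $y$. Let $\bar F=\sum_{x\in X}\mu(x)F(x)$ and $\bar H=\E_{\mu_i}H$. The base of the power in \eqref{eq:kernel} is positive, so $\kappa(x,y)\le e^{\vartheta\psi_x(y)}$. By \eqref{eq:moment} and Jensen's inequality, $\E[\bar F\bar H]\le2$.

For an integer $l\ge1$, let $S_l=\{v\in S:\iota(v)\le ls\}$. Consider the function $\mu F/\bar F$ restricted to $X\cap S_l$, and the function $\mu_iH/\bar H$ restricted to $\Omega_i\cap S_l$. Both have sum at most $1$. Since $\mu(X)\ge1/2$ and $w_i\ge\sqrt p$, both are bounded by $e^{(l+3)s}/|\Omega|$. We apply Lemma~\ref{lem:drc} to them, multiply by $w_i\bar F\bar H$, and take expectations, obtaining
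\begin{equation}\label{eq:layer}
\sum_{x\in X\cap S_l}\ \sum_{y\in\Omega_i\cap S_l}\mu(x)\mu(y)A(x,y)\kappa(x,y)\le2w_i\,pm\,e^{40(l+3)}.
\end{equation}

\medskip\noindent{\it Step 5: averaging over $x$.}
In this step, sums over pairs $(x,y)$ run over $x\in X$ and $y$ in a large part. Put
\[
\pi(x,y)=\frac{\mu(x)\mu(y)A(x,y)}p,\qquad\ell(x,y)=1+\Big\lfloor\frac{\iota(x)+\iota(y)}s\Big\rfloor,
\]
and abbreviate $\psi_x(y)$ to $\psi$. If $\ell(x,y)=l$ then $x,y\in S_l$, so \eqref{eq:layer} implies
\begin{equation}\label{eq:discount}
\sum\pi\kappa e^{-41\ell}\le2e^{120}m\sum_{l\ge1}e^{-l}\le m^2.
\end{equation}

The first marginal of $\pi$ is at most $10\mu$. The pairs in different parts contribute at most $9\mu$ to its second marginal, and the pairs in the same part have total mass at most $9p^{0.08}$. Using $\iota\le9h$ and $\E_\mu\iota\le\Ent(\mu)+1$, we find that
\begin{equation}\label{eq:ell}
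\sum\pi\le10,\qquad\sum\pi\ell\le10+\frac{19\,\E_\mu\iota+81p^{0.08}h}s\le12+\frac{19\Ent(\mu)}s.
\end{equation}

If $0\le\psi\le j$, then $\psi\le6\log\kappa$ by \eqref{eq:kernel}. If $\psi>j$, then $\psi\le je^{\psi-j}$. Applying $\log z\le z$ with $z=\kappa e^{-41\ell}/m^2$, we see that in every case
\[
\psi\le6\Big(41\ell+2\log m+\frac{\kappa e^{-41\ell}}{m^2}\Big)+je^{\psi-j}.
\]
By \eqref{eq:moment} we have $\sum\pi je^{\psi-j}\le2je^{-j}/p\le1$, because $j\ge p^{-1/2}/(2m)$. Together with \eqref{eq:discount} and \eqref{eq:ell}, this gives
\[
\sum\pi\psi\le130\log m+\frac{5000\Ent(\mu)}s.
\]
On the other hand, $\sum_{x\in X}\mu(x)Q(x)\le p+p\sum\pi\psi$ by \eqref{eq:small}. As $\mu(X)\ge1/2$, some $x\in X$ satisfies
\begin{equation}\label{eq:best}
\Lambda(x)\le p\Big(140\log m+\frac{5000\Ent(\mu)}s\Big).
\end{equation}

Take this $x$ and $\nu=\nu_x$. The increase from $h$ to $h'$ pays for the entropy term in \eqref{eq:best}. Indeed, by convexity,
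\[
\Ent(\nu)\ge\Ent(\mu)+\sum_v\iota(v)\big(\nu(v)-\mu(v)\big)\ge\Ent(\mu)-90ph\ge\Ent(\mu)-s.
\]
Combining this with \eqref{eq:cost} and \eqref{eq:best}, we get
\[
\Phi_{h'}(\nu)=\Phi_h(\nu)-\frac{5000p}{sh}\Ent(\nu)\le\Phi_h(\mu)+\frac ph(140\log m+5000),
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}(b).]
Let $h_k=sm^{1/3}(1-5000p/s)^{-k}$ and $U_0=\Omega$. The uniform measure $\mu$ has $W(\mu,\mu)\le3p$, so the minimum of $\Phi_{h_0}$ on $U_0$ is at most $3$. At step $k$, apply Lemma~\ref{lem:step} to a minimizer of $\Phi_{h_k}$ on $U_k$, obtaining a point $x_k$, and let $U_{k+1}=\{y\in U_k:A(x_k,y)=0\}$. Over all steps the minimum increases by at most
\[
\sum_{k\ge0}\frac{150p\log m}{h_k}=\frac{150\log m}{5000m^{1/3}}\le1.
\]
We can therefore continue as long as $h_k\le sm^{2/3}$, which holds for all $k\le s\log m/(30000p)$. The points $x_k$ project to distinct, pairwise nonadjacent vertices of $G$.
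\end{proof}

It remains to check that a minimal counterexample to the main theorem is sparse.

\begin{proof}[Proof of Theorem~\ref{thm:main}.]
In case (a), assume that $\varepsilon\le1/2$ and let $M=\delta\log t$. In case (b), set $\varepsilon=1/2$ and $M=\delta\log\log(t/s)$. Here $0<\delta<10^{-7}\varepsilon$ is sufficiently small in terms of $\varepsilon$. We prove the theorem with the constant $3/\delta$. If $M<1$, it follows from \eqref{eq:ES}. So assume that $M\ge1$. By the choice of $\delta$, both $t$ and $t/s$ are then as large as we wish.

Let $B(j)=t\,(t/(Mj))^{j-2}$. Since
\[
B(s)=\frac{s}{M^{s-2}}\Big(\frac ts\Big)^{s-1}\le\Big(\frac3M\Big)^{s-2}\binom{s+t-2}{s-1},
\]
it suffices to show that $r(j,t)\le B(j)$ for all $2\le j\le s$. Suppose not, and let $j$ be the least value for which this fails. We have $r(2,t)=B(2)$ and $M\le\delta\log t$, so Theorem~\ref{thm:AKS} shows that $j\ge200/\varepsilon$ when $\delta$ is small.

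Let $G$ be a $K_j$-free graph with $\alpha(G)<t$ on $N=r(j,t)-1\ge B(j)/2$ vertices, and let $p=6Mj/t$. In case (a) we have $p\le t^{-1/2}$, and in case (b) we have $p\le(s/t)^{1/2}$. For $1\le i\le j-2$, the common neighborhood of a clique of order $i$ is $K_{j-i}$-free, so its size is at most
\[
B(j-i)=B(j)\Big(\frac{Mj}t\Big)^i\Big(\frac j{j-i}\Big)^{j-i-2}\le2N\Big(\frac{eMj}t\Big)^i\le p^iN.
\]
Also $N\ge p^{-(j-2)}\ge p^{-j/2}$. Thus $G$ is $(j,p)$-sparse, while $\alpha(G)<t=6Mj/p$.

In case (a), $j\le t^{1/2-\varepsilon}\le p^{\varepsilon-1}$ and $\log(1/p)\ge\frac12\log t$, so Proposition~\ref{prop}(a) gives $\alpha(G)>6Mj/p$. In case (b), one of the two parts of Proposition~\ref{prop} applies, and $\log\log(1/p)\ge\frac12\log\log(t/s)$, so again $\alpha(G)>6Mj/p$. This contradiction proves the theorem.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:drc}}

We use dependent random choice (see \cite{FS}) to show that an overly dense pair of sets produces a clique with too many common neighbors. The use of such books against a Ramsey bound is also central to \cite{CGMS}. We lose very little here because we have nearly matching upper and lower bounds on the number of cliques.

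\begin{lemma}\label{lem:count}
Let $0<\theta<1$, and for $U\subseteq V(G)$ let $w(U)=(1-\theta)^{\alpha(G[U])}|U|$. If $i\ge1$ and $w(U)\ge(2/\theta)^{i-1}$, then $U$ contains at least $w(U)^i(\theta/2)^{\binom i2}$ ordered cliques of order $i$.
\end{lemma}

\begin{proof}
We induct on $i$, the case $i=1$ being clear. For $i\ge2$, choose $U'\subseteq U$ maximizing $w$, so that $|U'|\ge w(U')\ge w(U)\ge2/\theta$. Let $x\in U'$. The non-neighbors of $x$ in $U'\setminus\{x\}$ have smaller independence number than $U'$, so by maximality there are at most $(1-\theta)|U'|$ of them. The neighborhood $U_x$ of $x$ in $U'$ thus has size at least $\theta|U'|-1\ge\theta|U'|/2$, and $w(U_x)\ge\theta w(U)/2$. Apply the induction hypothesis to each $U_x$ and sum over $x$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:drc}.]
We may assume that $c<sm/40$, since otherwise the claimed bound exceeds $1$. Let $n=\lceil e^{-c}N\rceil$, so that $1/p\le n\le2e^{-c}N$. The function $n\xi/2$ takes values in $[0,1]$ and has sum at most $n$. It is therefore bounded above by a convex combination of indicators of $n$-element sets, and the same holds for $n\zeta/2$. Hence there are $n$-element sets $X,Y$ with
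\[
A(\xi,\zeta)\le4(\rho+1/n)\le4(\rho+p),
\]
where $\rho n^2$ is the number of adjacent pairs in $X\times Y$. We may assume that $\rho\ge p$.

Let $\sigma=\lfloor s/10\rfloor\ge s/20$ and $n_0=e^{2s}(2m/p)^\sigma$. We use Lemma~\ref{lem:count} with $\theta=p/m$. Since $\alpha(G)\le sm/p$, we have $w(U)\ge e^{-2s}|U|$. Every set $U$ therefore contains at least
\[
\big(e^{-2s}\max\{|U|-n_0,0\}\big)^\sigma\Big(\frac p{2m}\Big)^{\binom\sigma2}
\]
ordered cliques of order $\sigma$, and this expression is convex in $|U|$.

Pick $\sigma$ vertices of $Y$ independently and uniformly, and let $U$ be their common neighborhood in $X$. By convexity, $\E|U|\ge\rho^\sigma n$, and $\rho^\sigma n\ge p^{-3s/8}\ge2n_0$. On the other hand, sparseness shows that $G$ has at most $N^\sigma p^{\binom\sigma2}$ ordered cliques of order $\sigma$, and that each lies in $U$ with probability at most $(p^\sigma N/n)^\sigma$. Comparing the two estimates for the expected number of cliques in $U$ gives
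\[
\Big(\frac{\rho^\sigma n}{2e^{2s}}\Big)^\sigma\Big(\frac p{2m}\Big)^{\binom\sigma2}\le N^\sigma p^{\binom\sigma2}\Big(\frac{p^\sigma N}n\Big)^\sigma.
\]
Thus $(\rho/p)^\sigma\le2e^{2s+2c}(2m)^{\sigma/2}$, and so $\rho\le2e^{40}\sqrt{2m}\,p\,e^{40c/s}$. The lemma follows because $m$ is large.
\end{proof}

\section{The lower bound in Corollary~\ref{cor}}

The upper bound in Corollary~\ref{cor} follows from Theorem~\ref{thm:main}(a) and $\binom{s+t-2}{s-1}\le(2et/s)^s$. The lower bound uses the simpler of Brada\v{c}'s two constructions \cite{Br}, with his adaptation of the counting argument of Alon and R\"odl \cite{AR}. We include it only to record the dependence on $s$.

\begin{proof}[Proof of the lower bound in Corollary~\ref{cor}.]
Let $d=s-2$, and choose a prime $q$ between $t/(2s\log^2t)$ and $t/(s\log^2t)$. The projective space $PG(d,q)$ has $n\le2q^d$ points and equally many hyperplanes. Sample $N$ pairs $(a_i,b_i)$ independently and uniformly from the point--hyperplane pairs with $a_i\notin b_i$, of which there are at least $q^{2d}$. For $i<j$, join $i$ to $j$ if $a_i\in b_j$. The points $a_i$ of a clique are linearly independent, so this graph is $K_s$-free.

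An independent set of order $t$ gives a sequence $(a_1,b_1),\ldots,(a_t,b_t)$ with $a_i\notin b_j$ for all $i\le j$. We count these sequences. Let $B_i$ be the set of hyperplanes avoiding $a_1,\ldots,a_{i-1}$, so that $b_i\in B_i$. Let $P_i$ be the set of points on at most $|B_i|/(4q)$ members of $B_i$. The incidence graph has density at least $1/(2q)$ and second singular value $q^{(d-1)/2}$, so the expander mixing lemma gives $|P_i||B_i|\le16q^{d+1}$. Whenever $a_i\notin P_i$ we have $|B_{i+1}|\le(1-1/(4q))|B_i|$. Since $b_t\in B_{t+1}$, this happens at most $4q\log n$ times. The number of sequences is thus at most
\[
2^t\,n^{8q\log n}(16q^{d+1})^t\le\big(32e^{32d}q^{d+1}\big)^t,
\]
using $\log n\le2d\log q$ and $dq\log^2q\le t$.

The expected number of independent sets of order $t$ is therefore at most
\[
\Big(\frac{eN}t\cdot32e^{32d}q^{1-d}\Big)^t,
\]
which is less than $1$ for $N\le tq^{d-1}e^{-32d}/100$. Hence $r(s,t)\ge q^{s-3}e^{-O(s)}$. Since $s\ge\log t\ge\log q$, we conclude that $r(s,t)^{1/s}=\Omega(q)$.
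\end{proof}

\end{document}
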